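\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\M}{{\bf m}}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Rees}{\operatorname{Rees}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ass}{\operatorname{Ass}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
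\newcommand{\hgt}{\operatorname{ht}}

\begin{document}
\title[Integrally closed multiples of ideals]{Integrally closed multiples of ideals and their associated graded rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13B22; Secondary 13A30, 14E15, 14F17}
\keywords{integrally closed ideals, associated graded rings, Rees algebras, vanishing theorems}

\begin{abstract}
Products of integrally closed ideals of a regular local ring of dimension $2$ are integrally closed and have Cohen-Macaulay associated graded rings. We show that both properties are restored in every dimension by multiplying with one auxiliary ideal. Let $(R,\M)$ be a regular local ring which contains a field or is unramified. Given $\M$-primary ideals $I_1,\dots,I_r$, there is an $\M$-primary ideal $J$ such that every product $I_1^{a_1}\cdots I_r^{a_r}J^b$ with $b\geq1$ is integrally closed and has a Cohen-Macaulay associated graded ring. The proof uses resolution of singularities only for surfaces. Its geometric content is that every blow-up of an $\M$-primary ideal is dominated by a normal Cohen-Macaulay one whose structure sheaf has no higher cohomology.
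\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\M)$ be a regular local ring. If $\dim R=2$, Zariski proved that products of integrally closed ideals are integrally closed and factor uniquely \cite[Appendix 5]{ZS}. By the work of Lipman and Teissier \cite{LT}, their Rees algebras and associated graded rings are Cohen-Macaulay. All of this fails in dimension $3$, where even a normal ideal can have an associated graded ring which is not Cohen-Macaulay, see \cite{Cu,HH}. Positive results in higher dimension concern special ideals, such as the Goto-class of Conca, De Negri and Rossi \cite{CDR} or ideals with few generators \cite{AM,EGHU}.

The problem posed in \cite{CDR} is to find a class of $\M$-primary ideals with the features of the two-dimensional theory. Our goal is to show that such a class can be made large enough to contain a multiple of any given ideal. Assume that $R$ contains a field or is unramified, and let $I_1,\dots,I_r$ be arbitrary $\M$-primary ideals. We prove in Theorem \ref{main} that there is an $\M$-primary ideal $J$ such that
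$$\Rees(I_1^{a_1}\cdots I_r^{a_r}J^b)\ \text{ is normal and Cohen-Macaulay for all } a_i\geq0,\ b\geq1.$$
The associated graded rings of these ideals are then Cohen-Macaulay too. If $R$ is in addition complete or essentially smooth, there is a version for ideals of any height. When the residue field is countable, we obtain a single class which is closed under product, has unique factorization, consists of normal ideals with Cohen-Macaulay associated graded ring, and contains a multiple of every $\M$-primary ideal, see Corollary \ref{class}.

By Lipman's criterion \cite[4.1]{L3}, the theorem amounts to dominating a given blow-up of $R$ by a normal Cohen-Macaulay blow-up $Y$ such that $H^i(Y,\OO_Y)=0$ for $i>0$. In characteristic $0$ this follows from Hironaka's theorem \cite{Hi}, and in dimension $3$ from \cite{CP,CR}. In positive and mixed characteristic and dimension at least $4$ it is, to our knowledge, new.

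Two groups of earlier results come close. First, Chatzistamatiou and R\"ulling \cite{CR} proved the vanishing when $Y$ is regular, but a regular $Y$ is not known to exist. Second, Cohen-Macaulay blow-ups were constructed by Faltings \cite{F}, Brodmann \cite{Br}, Kawasaki \cite{K1,K2} and \v Cesnavi\v cius \cite{Ce}, and recently MacBrough \cite{M} obtained normal ones in every dimension. These constructions apply to singular rings as well. Hence they cannot by themselves give the vanishing above a prescribed blow-up, which is false already for a non-rational surface singularity.

We obtain the two properties of $Y$ separately. The vanishing is proved in Theorem \ref{ascent}, by presenting a suitable normalized blow-up as a tower of families of rational curves. It implies that the structure sheaves of a smooth variety and of its Riemann-Zariski space have the same cohomology, see Corollary \ref{RZ}. In Theorem \ref{macaulay} we show that a normal scheme which is Cohen-Macaulay off a divisor can be made Cohen-Macaulay without changing the complement of the divisor, the normality, or the cohomology. Ramified rings are not covered by our method, see Question \ref{que}.

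We use several known ideas. Blowing up a product of ideals generated by segments of a system of parameters is due to Faltings and Kawasaki. Placing a power of a divisor at the start of the system is due to \v Cesnavi\v cius. The existence of normal Cohen-Macaulay models is MacBrough's theorem, and Section \ref{flags} is included for the additional control that we need. Induction through families of curves is familiar from \cite{dJ}, and Theorem \ref{ascent} has an analytic precursor in the vanishing theorems for polydiscs of Bartenwerfer \cite{Ba} and van der Put \cite{vdP}.

\section{Acyclic morphisms and $h$-normal rings}

Rings and schemes are Noetherian, apart from integral closures not yet known to be finite. A regular sequence may generate the unit ideal, whose height is $\infty$. We abbreviate Cohen-Macaulay to CM and maximal Cohen-Macaulay to MCM; the zero ring and the zero module have these properties.

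\begin{definition}
A morphism $\pi:Y\to X$ is \emph{acyclic} if $\pi_*\OO_Y=\OO_X$ and $R^i\pi_*\OO_Y=0$ for $i>0$.
\end{definition}

Acyclic morphisms are stable under composition and flat base change. In this section and the next one we fix a ring $R$ and an element $h\in R$.

\begin{definition}
For an $R$-algebra $A$ we denote by $A^+$ the integral closure of the image of $A$ in $A_h$. We say that $A$ is \emph{$h$-normal} if $A\to A^+$ is bijective.
\end{definition}

The construction commutes with localization and with polynomial extensions. In particular every $R$-scheme $X$ has an $h$-normalization $X^+$.

Two remarks will be used without mention. If $h,f$ is a regular sequence on $A$, then $h$ is a non-zero-divisor on $A/fA$. If $A$ is CM and $A^+$ is finite over $A$, then $A^+$ is a CM ring iff it is an MCM $A$-module. Indeed, minimal primes contract to minimal primes, so contraction preserves heights by the dimension formula.

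\begin{lemma}\label{crit}
Let $h$ be a non-zero-divisor on $A$. Then $A$ is $h$-normal iff $\fp A_\fp$ is principal for every $\fp\in\Ass(A/hA)$. In particular:
\begin{itemize}
\item[(1)] being $h$-normal depends only on the $R$-algebra $A/h^2A$;
\item[(2)] if $A$ is $h$-normal, the primes in $\Ass(A/hA)$ have height $1$, and if moreover $A_h$ is CM, then $A$ satisfies $(S_2)$.
\end{itemize}
\end{lemma}
\begin{proof}
If the condition holds, these rings $A_\fp$ are discrete valuation rings. If $x/h^k$ is integral over $A$, then $x\in h^kA_\fp$ for all $\fp\in\Ass(A/h^kA)=\Ass(A/hA)$, and so $x\in h^kA$. Conversely, let $A$ be $h$-normal and local with maximal ideal $\fp=hA:x$. Since $x/h$ is not integral over $A$, the determinant trick gives $(x/h)\fp\not\subseteq\fp$. Hence $(x/h)\fp=A$ and $\fp$ is principal.
\end{proof}

The next lemma says that the $h$-normalization is stable under small perturbations.

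\begin{lemma}\label{approx}
Let $h$ be a non-zero-divisor on the $R$-algebras $A$ and $A'$. Assume that $\fc=h^cA^+$ is contained in $A$, and let an isomorphism $A/h^mA\cong A'/h^mA'$ of $R$-algebras be given, with $m\geq2c+2$. Let $\fc'\subseteq A'$ be the ideal corresponding to $\fc$. Then $h^cA'^+=\fc'$, and there is an induced isomorphism
$$A^+/h^{m-2c}A^+\cong A'^+/h^{m-2c}A'^+,$$
compatible with localization.
\end{lemma}
\begin{proof}
We have $\fc^2=h^c\fc$, and this ideal contains $h^m$. Hence $\fc'^2=h^c\fc'$, so that $C=h^{-c}\fc'$ is a finite $A'$-algebra. For $x\in\fc$ let $x'\in\fc'$ correspond to $x$ modulo $h^m$. The rule $x/h^c\mapsto x'/h^c$ is an $R$-linear bijection $A^+/h^{m-2c}A^+\to C/h^{m-2c}C$. It is multiplicative, because $xy=h^cz$ implies $x'y'\equiv h^cz'$ modulo $h^m$. By \ref{crit}(1) the ring $C$ is $h$-normal, that is, $C=A'^+$.
\end{proof}

We can now describe the blow-up of $(f,h^N)$ for large $N$. For normal surfaces, part (3) below produces $p_g$-ideals in the sense of \cite{OWY}.

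\begin{proposition}\label{tube}
Let $A$ be $h$-normal, let $f\in A$ be a non-zero-divisor modulo $h$, and set $D=A/fA$. Assume that $h^cD^+\subseteq D$ and $N\geq2c+2$. Set $E=A[w]/(fw-h^N)$. We have:
\begin{itemize}
\item[(1)] There is a natural isomorphism $E^+/E\cong(D^+/D)[w]$.
\item[(2)] If $A/hA$ and $D^+/hD^+$ are CM, then so is $E^+/hE^+$.
\item[(3)] The $h$-normalized blow-up of $(f,h^N)$ is acyclic over $A$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\fc$ and $\fb$ be the preimages in $A$ of $h^cD^+$ and $h^ND^+$. Then $\fb=h^{N-c}\fc+fA$ and $\fc^2\subseteq h^c\fc+fA$. As $N\geq2c$, it follows that $\fb^2\subseteq(f,h^N)\fb$. Now $h$ is a non-zero-divisor on $E$ and $f$ is a unit of $E_h$. Hence $F=f^{-1}\fb E$ is a finite $E$-subalgebra of $E_h$. The chain $fF=\fb E\subseteq E\subseteq F$ has quotients
\begin{equation}\label{filtr}
E/\fb E=(D/h^ND^+)[w],\qquad F/E\cong\fb E/fE\cong(D^+/D)[w].
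\end{equation}

(1) We show that $F=E^+$. By (\ref{filtr}) the sequence $f,w$ is regular on $F$, so no prime in $\Ass(F/hF)$ contains both $f$ and $w$. By \ref{crit} it suffices to see that $F_f$ and $F_w$ are $h$-normal. The first ring is $A_f$. For the second, $E_w$ agrees with $D[w^{\pm1}]$ modulo $h^N$. Thus \ref{approx} gives $E_w^+=h^{-c}\fc E_w\subseteq F_w$, and equality follows.

(2) We may assume that $A$ is local of dimension $d$ and that $h,f$ are not units. Then $A$ and $D$ are CM and $D^+$ is MCM over $D$. So $D^+/D$ and $D/h^ND^+$ have depth at least $d-2$, that is, they are MCM over $A/(f,h^N)$. By (\ref{filtr}), $F/fF$ is MCM over $E/fE=(A/(f,h^N))[w]$. Since $F_f=A_f$, the ring $F$ is CM.

(3) By \ref{approx}, replacing $f$ with $f+h^N$ preserves the hypotheses and the ideals $\fc$ and $\fb$. The blow-up $Z\subseteq\PP^1_A$ is covered by the spectra of the two resulting rings $E$. Hence $\OO_Z^+(1)=\fb\OO_Z$ is generated by global sections. So $\OO_Z^+$ is a quotient of a sum of copies of $\OO_{\PP^1}(-1)$ and has no higher cohomology. Its ring of global sections is $A$, because $A$ is $h$-normal.
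\end{proof}

\section{Flags, deep sequences and adapted sequences}\label{flags}

In this section we construct acyclic blow-ups which are normal and CM. We refer to \cite{Ha} for duality.

A dualizing complex $\omega_P$ of a ring $P$ is called \emph{normalized} if it is represented by a complex whose term of degree $i$ is the sum of the injective hulls of the modules $P/\fp$ with $\hgt\fp=i$. Over a domain every dualizing complex has a normalized shift. If $\omega_P$ is normalized, so is $\omega_P\otimes_PP[s]$. Fix a normalized $\omega_P$ and set $\DD=\operatorname{RHom}_P(-,\omega_P)$.

A finite $P$-module $M$ is \emph{pure of height $c$} if all its associated primes have height $c$. In this case $\DD(M)[c]$ has no cohomology in negative degrees, and we set
$$M^\vee=H^0(\DD(M)[c]),\qquad T(M)=\tau_{\geq1}(\DD(M)[c]).$$
The module $M$ is CM iff $T(M)=0$. The module $M^\vee$ is pure of height $c$. The map $M\to M^{\vee\vee}$ is bijective at primes of height at most $c+1$, hence everywhere if $M$ satisfies $(S_2)$. If a finite $P$-algebra $B$ is pure of height $c$, then $\DD(B)[c]$ is a normalized dualizing complex of $B$ and
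\begin{equation}\label{heights}
\hgt\mathfrak q=\hgt(\mathfrak q\cap P)-c\quad\text{for all }\mathfrak q\in\Spec B.
\end{equation}
So $B$ is CM, or $(S_2)$, as a ring iff it is so as a $P$-module.

For a bounded complex $S$ with finitely generated cohomology we set
$$\delta_c(S)=\tau_{\geq1}(\DD(S)[c+1]),\qquad\Psi(S)=S\oplus\tau_{\geq1}(S[1]).$$
These functors are $P$-linear and commute with localization and polynomial extensions. An element \emph{kills} $S$ if it acts as zero on $S$ in the derived category. Such elements form an ideal which commutes with localization and defines the support of $S$.

\begin{lemma}\label{defect}
Let $M$ be pure of height $c$. We have:
\begin{itemize}
\item[(1)] $T(M^\vee)\cong\delta_c(T(M))$.
\item[(2)] If $H^i(S)=0$ for $i\leq0$, then $\delta_c(S)$ vanishes at primes of height at most $c+2$.
\item[(3)] If $M$ satisfies $(S_2)$ and $g$ is a non-zero-divisor on $M$ which kills $T(M)$, then $M/gM$ is pure of height $c+1$ and $T(M/gM)\cong\Psi(T(M))$.
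\end{itemize}
\end{lemma}
\begin{proof}
Applying $\DD(-)[c]$ to the triangle $M^\vee\to\DD(M)[c]\to T(M)$ gives a triangle
\begin{equation}\label{triangle}
\DD(T(M))[c]\longrightarrow M\longrightarrow\DD(M^\vee)[c],
\end{equation}
and (1) follows by truncation. At a prime of height $e$ the cohomology of $\DD(S)$ lies in degrees at most $e-1$, which gives (2).

In (3) purity follows from $(S_2)$. The complex $\DD(M/gM)[c+1]$ is the cone of $g$ on $\DD(M)[c]$. The cone of $g$ on $M^\vee$ lies in degrees at most $0$, and the cone of $g$ on $T(M)$ is $T(M)\oplus T(M)[1]$. Now truncate.
\end{proof}

Until the end of the proof of \ref{local} we assume, unless otherwise stated:
\begin{itemize}
\item[$(*)$] $R$ is reduced, excellent and $h$-normal, it has a normalized dualizing complex, and $R_h$ is CM.
\end{itemize}
Set $S_1=T(R)$ and $S_{j+1}=\delta_j\delta_j\Psi(S_j)$. Let $\fa_{j+1}(R)$ be the ideal of the elements which kill $S_j$, and set $\fa_1(R)=\fa_2(R)$. By linearity these ideals form an increasing chain, and they contain a power of $h$. Since $R=R^{\vee\vee}$, parts (1) and (2) of \ref{defect} give
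\begin{equation}\label{codim}
\hgt\fa_j(R)\geq j+1.
\end{equation}

\begin{definition}\label{deep}
A sequence $f_1,\dots,f_n$ is \emph{deep} for $R$ if:
\begin{itemize}
\item[(1)] it is a regular sequence on $R_h$, and $\hgt(h,f_1,\dots,f_j)\geq j+1$ for every $j$;
\item[(2)] $f_j\in\fa_j(R)$ for every $j$.
\end{itemize}
\end{definition}

To any sequence $f_1,\dots,f_n$ in any ring $R$ we attach projective $R$-schemes $W_j$, with line bundles $\LL_j$ and maps $\lambda_j:\LL_j\to\OO_{W_j}$. We start with $W_1=\Spec R$, $\LL_1=\OO$ and $\lambda_1=f_1$. Then $W_{j+1}\subseteq\PP(\LL_j\oplus\OO)$ is the subscheme on which $(\lambda_j,f_{j+1})$ factors through a map $\lambda_{j+1}$ from the universal quotient $\LL_{j+1}$. We call $W(R;f_1,\dots,f_n)=W_n$ the \emph{flag} of the sequence; for $n=0$ it is $\Spec R$. It commutes with base change.

The scheme $W_j$ is covered by affine charts, whose rings $C$ are quotients of $P_j=R[s_1,\dots,s_{j-1}]$. On a chart, $\lambda_j$ is one of $f_1,\dots,f_j$ and generates $(f_1,\dots,f_j)C$. The two charts of $W_{j+1}$ over $C$ are $C[s_j]/(g)$, where
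\begin{equation}\label{charts}
g=\lambda_j-s_jf_{j+1},\ \ \lambda_{j+1}=f_{j+1}\qquad\text{or}\qquad g=f_{j+1}-s_j\lambda_j,\ \ \lambda_{j+1}=\lambda_j.
\end{equation}
Suppose that the sequence is regular. By induction $\lambda_j,f_{j+1},\dots,f_n$ is regular on $C$, the element $g$ is a non-zero-divisor, and $C[s_j]/(g)$ is a subring of $C_{\lambda_{j+1}}$. Hence $f_1$ is a non-zero-divisor on the flag, and the flag is reduced, or CM, if $R$ is.

\begin{proposition}\label{weak}
Let $f_1,\dots,f_n$ be deep for $R$, with $n\geq\dim R$, and let $W$ be its flag. Then $W^+$ is finite over $W$, it is CM, and it is acyclic over $R$. Moreover $f_1$ is a non-zero-divisor on $\OO_W^+/h\OO_W^+$.
\end{proposition}
\begin{proof}
The case $n=0$ is trivial. We prove by induction on $j$ that the $h$-normalization $B$ of a chart of $W_j$ has the following properties:
\begin{itemize}
\item[(a)] $B$ is finite over $P_j$ and pure of height $j-1$;
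\item[(b)] no prime in $\Ass(B/hB)$ contains $\lambda_j$ or $f_1$;
\item[(c)] $T(B)\cong S_j\otimes_RP_j$.
\end{itemize}
Note that $B$ then satisfies $(S_2)$ by \ref{crit}. For $j=1$ the assertions are clear.

Assume them for $j$ and set $M=B[s_j]/(g)$, with $g$ as in (\ref{charts}). The next ring to be considered is $M^+$. By (b), $h$ is a non-zero-divisor on $M$. So $M$ is reduced and $M^+$ is finite over $M$. The element $g$ is a non-zero-divisor on $B[s_j]$. It kills $S_j\otimes_RP_{j+1}$, because $f_1,\dots,f_{j+1}\in\fa_{j+1}(R)$. By \ref{defect}(3), $M$ is pure of height $j$ and $T(M)\cong\Psi(S_j)\otimes_RP_{j+1}$. This gives (a) for $M^+$.

Let $\fp\subset P_{j+1}$ be a prime of height at most $j+1$ in the support of $M$, with $h\in\fp$. Since $\hgt(h,f_1,\dots,f_{j+1})\geq j+2$, we have $\lambda_{j+1}\notin\fp$. After inverting $\lambda_{j+1}$ the rings $B$, $M$ and $M^+$ coincide. In view of \ref{crit} and (\ref{heights}), this gives (b). It also shows that $M^+/M$ vanishes at all primes of height at most $j+1$. Hence $(M^+)^\vee=M^\vee$, and $M^+=M^{\vee\vee}$ as $M^+$ satisfies $(S_2)$. Now (c) follows by applying \ref{defect}(1) twice.

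By (\ref{codim}) we have $S_n=0$, so $W^+$ is CM.

It remains to see that $W_{j+1}^+\to W_j^+$ is acyclic. Over $B$ the source is $Z^+$, where $Z\subset\PP^1_B$ is defined by the linear form $G$ with coefficients $\lambda_j,f_{j+1}$. As $G$ is a non-zero-divisor, $Z$ is acyclic over $B$. Set $\fa=\fa_{j+1}(R)$. Outside $V(\fa)$ the scheme $Z$ is CM by (c), so it equals $Z^+$. By (\ref{heights}) and (\ref{codim}), $V(\fa)$ has codimension at least $2$ in $Z^+$ and at least $3$ in $\Spec B$. Both schemes satisfy $(S_2)$, and therefore
$$\OO_Z^+/\OO_Z\cong\mathcal H^1_\fa(\OO_Z)\cong\ker\big(H^2_\fa(B)\otimes\OO_{\PP^1}(-1)\overset{G}\longrightarrow H^2_\fa(B)\otimes\OO_{\PP^1}\big).$$
The $\fa$-torsion of $\omega_{P_j}$ lies in degrees at least $j+2$. So the local cohomology of $\DD(B^\vee)[j-1]$ with support in $\fa$ lies in degrees at least $3$. By (\ref{triangle}) we get $H^2_\fa(B)\cong H^2(\DD(T(B))[j-1])$, and this module is killed by $\fa$. Thus $G$ acts as zero, and $\OO_Z^+/\OO_Z\cong H^2_\fa(B)\otimes\OO_{\PP^1}(-1)$ has no cohomology.
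\end{proof}

The flag modifies $\Spec R$ also outside $V(h)$. To avoid this we will add a large power of $h$ to the ideals $(f_1,\dots,f_j)$, and this requires a stronger condition on the sequence. Set
$$R_i=(R/(f_1,\dots,f_i))^+.$$
Suppose that \ref{deep}(1) holds and that $R_h/(f_1,\dots,f_i)$ is reduced. Then $R_i$ is finite over $R$ and pure of height $i$, so it satisfies $(*)$. By (\ref{heights}), the sequence $f_{i+1},\dots,f_n$ satisfies \ref{deep}(1) in $R_i$.

\begin{definition}
A sequence $f_1,\dots,f_n$ is \emph{adapted} if it satisfies \ref{deep}(1) and, for $0\leq i\leq n$, the ring $R_h/(f_1,\dots,f_i)$ is reduced and $f_{i+1},\dots,f_n$ is deep for $R_i$.
\end{definition}

In the next lemma $(*)$ is not assumed.

\begin{lemma}\label{divisor}
Let $f_1,\dots,f_n$, with $n\geq1$, be regular on $R_h$. Assume that, for $1\leq i\leq n$, the $h$-normalization of the flag $W(R/(f_1,\dots,f_i);f_{i+1},\dots,f_n)$ is finite over it, CM, and acyclic over $R_i$. Let $D$ be the subscheme of $W(R;f_1,\dots,f_n)$ defined by $f_1$. Then $D^+$ is finite over $D$, CM, and acyclic over $R_1$.
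\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=1$ being the hypothesis. Let $U$ and $U'$ be the parts of $D^+$ over the charts $f_2=sf_1$ and $f_1=sf_2$ of $W_2$.

For $U$, consider the ring $R[s]/(f_2-sf_1)$ and the sequence $f_1,f_3,\dots,f_n$. The successive quotients are the rings $(R/(f_1,\dots,f_i))[s]$ with $i\geq2$. By induction $U$ is finite over its image in $D$, CM, and acyclic over $R_2[s]$.

For $U'$, set $W'=W(R/f_1R;f_2,\dots,f_n)$ and let $D'\subseteq W'$ be defined by $f_2$. The hypothesis applies to $W'^+$ and the induction to $D'^+$. The part of $D$ in question is the relative spectrum of the graded algebra $\OO_{W'}[s]/(sf_2)=\OO_{W'}\oplus s\OO_{D'}[s]$. Its $h$-normalization is graded \cite[2.3.2]{HS}. Setting $s=0$ or $s=1$ in equations of integral dependence, we find that it is
$$\OO_{W'}^+\oplus s\,\OO_{D'}^+[s].$$
This algebra is finite. It is an extension of $\OO_{W'}^+$ by $\OO_{D'}^+[s]$, and both are MCM over $\OO_{W'}^+[s]/(sf_2)$, which is CM because $f_2$ is a non-zero-divisor on $\OO_{W'}^+$. Hence $U'$ is CM. It has no higher cohomology, and its global sections are $R_1\oplus sR_2[s]$.

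The intersection $U\cap U'$ is obtained by inverting $s$. So the cohomology of $D^+$ is that of the complex
$$(R_1\oplus sR_2[s])\oplus R_2[s^{-1}]\longrightarrow R_2[s^{\pm1}].$$
This map is surjective with kernel $R_1$.
\end{proof}

\begin{proposition}\label{local}
Let $f_1,\dots,f_n$ be adapted, with $n\geq\max\{1,\dim R\}$. For $N\gg0$ the $h$-normalized blow-up $X$ of
$$\prod_{j=1}^n(h^N,f_1,\dots,f_j)$$
is CM and acyclic over $R$.
\end{proposition}
\begin{proof}
The scheme $X$ maps to the $h$-normalized blow-up $Z$ of $(h^N,f_1)$, and $Z$ is acyclic over $R$ by \ref{tube}(3). Moreover $Z$ is covered by the two affine open sets on which $(h^N,f_1)$ is generated by $f=f_1$ and by $f=f_1+h^N$. Fix one of the two values of $f$, and let $U\subseteq X$ be the preimage of the corresponding open set. As $Z$ is $h$-normal, the direct image of $\OO_X$ is $\OO_Z$. It therefore suffices to show that $U$ is CM and that $H^i(U,\OO_U)=0$ for $i>0$.

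Set $Y=W(R;f,f_2,\dots,f_n)^+$ and let $D\subseteq Y$ be defined by $f$. Over $E=R[w]/(fw-h^N)$ the ideal to be blown up is $\prod_j(f,f_2,\dots,f_j)$. Its blow-up is the closure of $\Spec E_h$ in $W(E;f,f_2,\dots,f_n)$. Hence $U$ is the relative spectrum of
$$\big(\OO_Y[w]/(fw-h^N)\big)^+.$$
We claim that there is an integer $c$ such that, for all $N\gg0$:
\begin{itemize}
\item[(a)] $Y$ is projective over $R$ and $f$ is a non-zero-divisor on $\OO_Y/h\OO_Y$;
\item[(b)] $h^c\OO_D^+\subseteq\OO_D$;
\item[(c)] $\OO_Y/h\OO_Y$ and $\OO_D^+/h\OO_D^+$ are CM and have no higher cohomology.
\end{itemize}

For $f=f_1$ nothing depends on $N$. The claim follows from \ref{weak}, applied to $R$ and to each $R_i$, together with \ref{divisor}. Enlarge $c$ so that $h^cM^+\subseteq M$ for each of the finitely many rings $M$ in the proof of \ref{weak} for $R$.

For $f=f_1+h^N$ we follow the same tower of charts, and mark the new rings by a prime. Suppose that $B$ and $B'$ agree modulo $h^m$, where $2c+2\leq m\leq N$. Then so do $M=B[s_j]/(g)$ and $M'=B'[s_j]/(g')$. Since $g'$ is a non-zero-divisor on $(B'/hB')[s_j]$, the element $h$ is a non-zero-divisor on $M'$. By \ref{approx}, $M'^+$ is finite over $M'$ and agrees with $M^+$ modulo $h^{m-2c}$. These identifications are compatible with localization, so they glue. Let $N\geq2cn+2$. Then the two schemes $Y$ agree modulo $h^{2c+2}$, and so do the two schemes $D$. One more application of \ref{approx} proves the claim.

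By \ref{tube}(2), $U$ is CM along $V(h)$. Elsewhere it is open in $\Spec R_h$, so it is CM. Its higher cohomology is supported on $V(h)$, and we may localize $R$ at a prime containing $h$. By (c) and Nakayama's lemma, $\OO_Y$ and $\OO_D^+$ have no higher cohomology. All closed points of $Y$ now lie in $V(h)$, so $f$ is a non-zero-divisor on $\OO_Y$. It follows that $\OO_D$, $\OO_D^+/\OO_D$ and $\OO_Y[w]/(fw-h^N)$ have no higher cohomology. We conclude by \ref{tube}(1).
\end{proof}

We pass to the projective case. Let $\Lambda$ be an excellent local ring with a dualizing complex. Let $X$ be a normal integral projective $\Lambda$-scheme with an ample line bundle $\OO(1)$. Let $\fh\subsetneq\Lambda$ be an ideal such that $\fh\OO_X$ is invertible, and set $H=V(\fh\OO_X)$. Assume that $X\setminus H$ is CM.

Every non-empty closed subset of $X$ meets $H$. Small affine open sets satisfy $(*)$, with $h$ a local equation of $H$. A sequence of sections of powers of $\OO(1)$ is called adapted if it is so on these open sets.

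\begin{lemma}\label{exist}
There are adapted sequences of every length on $X$.
\end{lemma}
\begin{proof}
Let $f_1,\dots,f_{j-1}$ be adapted, with zero scheme $C$. The components of $C$ have codimension $j-1$, and those of $C\cap H$ have codimension $j$. The preimages of the ideals $\fa_{j-i}(R_i)$, for $0\leq i<j$, glue to coherent ideals of $\OO_X$. Let $\fd$ be their intersection. It contains a power of $\fh$, and $V(\fd)$ has codimension at least $j+1$ by (\ref{heights}) and (\ref{codim}). We need a section $f$ of a twist of $\fd$ which vanishes on no component of $C\cap H$ and cuts out a reduced Cartier divisor on $C\setminus H$.

Let $\Gamma$ be the finite set of the points of $C\setminus H$ whose local ring on $C$ is singular of dimension $1$. By graded prime avoidance there is $g\in H^0(X,\fd(a))$, with $a>0$, which vanishes at no point of $\Gamma$ and on no component of $C\cap H$. Let $\Sigma$ be the set of the generic points of $C\cap H\cap V(g)$. If $\Sigma$ is empty, then so is $C\cap V(g)$, and we take $f=g$.

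Otherwise let $A$ be the semilocal ring of $C_{\rm red}$ at $\Sigma$. It has dimension $2$. Trivialize $\OO(1)$ over $A$. By graded prime avoidance, some power $\fh^m$ with $m>0$ contains an element $\eta$ which generates $\fh^mA$.

By embedded resolution on excellent surfaces \cite{L2}, there is a proper birational map $S\to\Spec A$ such that $S$ is regular and $g\eta$ has simple normal crossings. It is an isomorphism over the regular non-closed points. Let $F$ be the union of the components of $V(g)\subset S$ which are not contained in $V(\eta)$. All closed points of $S$ lie in $V(\eta)$. Hence at each closed point $\xi$ of $F$ there are regular parameters $x,z$ such that, up to units,
$$g=x^ez^\alpha,\qquad\eta=z^\beta,\qquad e,\beta\geq1.$$
Since $A$ is regular at the minimal primes of $g$, the scheme $F$ is the normalization of $\Spec(A/gA)_{\rm red}$.

Fix a large prime number $v$, greater than all the exponents $e$. Using the conductor of this normalization, we find $y_0\in A$ which has order $v$ on $F$ at every $\xi$. Let $k$ be a large integer, prime to $v$ and divisible by all the exponents $e$. Lift $y_0$ to the semilocal ring of $X$ at $\Sigma$, and extend the ideal it generates to a coherent ideal of $\OO_X$. Since $k$ is large, the twist of this ideal by $\OO(ka)$ has a section $y$ with $yA=y_0A$. We set
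$$f=g^k+\eta^Ly,$$
where $L$ is a large multiple of $k$. This is a section of $\fd(ka)$, and $V(f)\cap H=V(g)\cap H$ as sets.

Every component of $C\cap V(f)$ has codimension at most $j$ and meets $H$. Hence it has codimension $j$ and contains a point of $\Sigma$. As $C\setminus H$ is CM, it remains to show that $f$ is a uniformizer at every height $1$ prime of $A$ containing it. For large $L$ no such prime belongs to $\Gamma$, by Krull's intersection theorem. So we may work on $S$, outside $V(\eta)$.

At a closed point of $S$ outside $F$, the element $g^k$ divides $\eta^{L-1}$, and $f$ is a unit times $g^k$. At $\xi\in F$ we have
$$f=z^{k\alpha}\big(u_1x^{ke}+u_2z^r+bxz^{r-v}\big),\qquad r=L\beta-k\alpha+v,$$
with units $u_1,u_2$. Here $r$ is prime to $ke$, and $r>kev$ for large $L$. Give weight $r$ to $x$ and weight $ke$ to $z$. The initial form of the second factor is then $u_1x^{ke}+u_2z^r$, which is irreducible over the residue field. Hence that factor is a prime element of $\OO_{S,\xi}$, and we are done.
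\end{proof}

We arrive at the main result of the section.

\begin{theorem}\label{macaulay}
With the notation above, there is a coherent ideal of $\OO_X$ containing a power of $\fh$ whose normalized blow-up is CM and acyclic over $X$.
\end{theorem}
\begin{proof}
Take an adapted sequence of length $n=\dim X$, and let $\mathcal F_j$ be the ideal of the zero scheme of $f_1,\dots,f_j$. Apply \ref{local} on a finite affine cover to $\prod_j(\fh^N\OO_X+\mathcal F_j)$, with $N\gg0$. The blow-up is normal outside $H$, so its $h$-normalization is its normalization.
\end{proof}

\section{The classes $\A$ and $\A^*$}

\begin{definition}
Let $B$ be a normal domain. If $B$ is excellent, $\A(B)$ is the set of the non-zero ideals whose normalized blow-up is acyclic over $B$. In general, $\A^*(B)$ is the set of the non-zero ideals $I$ such that $\Rees(I)$ is normal and CM. An ideal $I$ \emph{divides} the ideals of the form $IJ$.
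\end{definition}

If $I\in\A^*(B)$, then all the powers of $I$ are integrally closed. If moreover $B$ is CM, then $\gr_I(B)$ is CM by \cite[1.1]{Hu}.

Our starting point is a theorem of Lipman \cite[1.2]{L1}: a proper birational morphism from a normal scheme to a regular scheme of dimension at most $2$ is acyclic. The next lemma extends it to families of lines. No assumption other than normality is made on the singularities of the base.

\begin{lemma}\label{curves}
Let $X$ and $Y$ be excellent normal integral schemes, and let $g:Y\to\PP^1_X$ be projective and birational. If the fibres of $p:Y\to X$ have dimension at most $1$, then $g$ is acyclic.
\end{lemma}
\begin{proof}
We have $g_*\OO_Y=\OO$ and $R^ig_*\OO_Y=0$ for $i\geq2$. Let $Z\subset\PP^1_X$ be the closed set over which the fibres of $g$ are infinite. Outside $Z$ the map $g$ is an isomorphism. By hypothesis $Z$ contains no fibre of $\PP^1_X\to X$, so it is finite over $X$. The direct image of $R^1g_*\OO_Y$ on $X$ is $R^1p_*\OO_Y$. Hence it suffices to show that the latter sheaf vanishes.

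If it does not, localize at a generic point of its support. Then $X=\Spec B$ with $(B,\mathfrak n)$ local, and $R^1p_*\OO_Y$ vanishes on the punctured spectrum $U$. By Lipman's theorem, $\dim B\geq2$. Passing to $B[T]_{\mathfrak nB[T]}$, we may assume that the residue field is infinite. Then some section of $\PP^1_X$ avoids $Z$, and so $p$ has a section $\sigma$.

By the dimension formula, the closed fibre has codimension at least $\dim B\geq2$ in $Y$. Since $Y$ is normal, the restriction
$$H^1(Y,\OO_Y)\longrightarrow H^1(p^{-1}U,\OO_Y)$$
is injective. The map $p^*:H^1(U,\OO_U)\to H^1(p^{-1}U,\OO_Y)$ is an isomorphism, and its inverse is $\sigma^*$. But the restriction followed by $\sigma^*$ factors through $H^1(X,\OO_X)=0$. Hence $H^1(Y,\OO_Y)=0$, a contradiction.
\end{proof}

\begin{theorem}\label{ascent}
Let $B$ be an excellent normal domain.
\begin{itemize}
\item[(1)] If every non-zero ideal of $B$ divides an ideal in $\A(B)$, then every non-zero ideal of $B[x]$ divides an ideal in $\A(B[x])$.
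\item[(2)] Let $B$ be $\mathbb Z$-graded, let $t\in B$ be homogeneous and non-zero, and set $\deg x=1$. Call an ideal admissible if it is homogeneous and contains a power of $t$. If for every admissible $I\subseteq B$ there is an admissible $J$ with $IJ\in\A(B)$, then the same is true in $B[x]$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $I\subseteq B[x]$ be the given ideal. In case (1), $I$ becomes principal over the fraction field of $B$. Multiplying $I$ by a non-zero rational function changes no blow-up, so we may assume that $I$ contains a non-zero element $t\in B$. Thus in both cases $I$ contains a power of $t$.

Choose $e$ such that $I$ is generated by the $B$-module $M_0$ of its elements of degree at most $e$ in $x$. Let $q_0,\dots,q_r$ generate $M_0$, and set $M=M_0+xM_0$. Let $F_k$ be the free module of the polynomials of degree at most $k(e+1)$. Then $M^k\subseteq F_k$, with equality after inverting $t$.

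The graph of $(q_0:\dots:q_r)$ is a $B_t$-point of the Hilbert scheme of $\PP^1\times\PP^r$ with Hilbert polynomial $k(e+1)+1$. For $k\gg0$ this Hilbert scheme is closed in a Grassmannian of quotients of $H^0(\OO(k,k))$. The Pl\"ucker coordinates of our point are the maximal minors of the map $H^0(\OO(k,k))\to F_k$, whose image is $M^k$. They generate the Fitting ideal
$$\fj=\operatorname{Fitt}_0(F_k/M^k)\subseteq B.$$
It contains a power of $t$, and in case (2) it is homogeneous.

By hypothesis there is $\fj'$, admissible in case (2), such that the normalized blow-up $X$ of $\fj\fj'$ is acyclic over $B$. Since $\fj\OO_X$ is invertible, our point extends to an $X$-point of the Hilbert scheme. The corresponding family is flat over $X$, so it is the closure of the graph. By \ref{curves}, its normalization $Y$ is acyclic over $\PP^1_X$.

The part of $Y$ over $\mathbb A^1_X$ is the normalized blow-up of $I\OO_{\mathbb A^1_X}$, that is, the normalized blow-up of the ideal $I\fj\fj'$ of $B[x]$. As $\mathbb A^1_X$ is acyclic over $B[x]$, we get $I\fj\fj'\in\A(B[x])$.
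\end{proof}

\begin{corollary}\label{smooth}
Let $A$ be a domain of one of the following types:
\begin{itemize}
\item[(1)] a localization of an \'etale algebra over $P=B[x_1,\dots,x_m]$, where $B$ is an excellent regular domain of dimension at most $2$;
\item[(2)] a power series ring over a complete discrete valuation ring $V$.
\end{itemize}
Then every non-zero ideal $I$ of $A$ divides an ideal in $\A(A)$.
\end{corollary}
\begin{proof}
(1) The assertion holds for $P$ by Lipman's theorem and \ref{ascent}(1). We may assume that $A$ is \'etale over $P$. By the flattening theorem \cite[I.5.2.2]{RG}, the strict transform of the blow-up of $I$ is flat over some blow-up of $P$. Hence there is $\fj\in\A(P)$ such that the strict transform $Z$ is flat over the normalized blow-up $X$ of $\fj$. Being flat and generically finite, $Z$ is quasi-finite over $X$. So $Z\to X\times_P\Spec A$ is finite and birational with normal target, that is, an isomorphism. Thus $X\times_P\Spec A$ is the normalized blow-up of $I\fj$, and it is acyclic over $A$.

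(2) We use induction on the number of variables. Divide $I$ by a power of the uniformizer of $V$ and change the variables. By Weierstrass preparation we may then assume that $A=B[[x]]$ and that $I$ is extended from $B[x]$. The assertion holds for $B[x]$ by \ref{ascent}(1). The map $B[x]\to A$ is regular, so normalized blow-ups commute with this base change.
\end{proof}

\begin{corollary}\label{RZ}
Let $X$ be an integral scheme, smooth over an excellent regular scheme of dimension at most $2$ (e.g.~over a field). For every $i$ one has
$$H^i(X,\OO_X)=\varinjlim H^i(Y,\OO_Y),$$
where $\pi:Y\to X$ runs over the blow-ups of the non-zero coherent ideals.
\end{corollary}
\begin{proof}
A blow-up of an open subset of $X$ extends to a blow-up of $X$, and a normalized blow-up is again a blow-up. So \ref{smooth}(1) gives $\varinjlim R^i\pi_*\OO_Y=0$ for $i>0$. Now use the Leray spectral sequence.
\end{proof}

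The limit in \ref{RZ} is the cohomology of the Riemann-Zariski space of $X$. In particular one recovers, for such schemes, the birational invariance of $H^i(X,\OO_X)$ proved in \cite{CR}.

Even if $I$ is $\M$-primary, the multiplier provided by \ref{ascent}(1) need not be, since it involves fewer variables. We overcome this by applying the graded statement to the extended Rees algebra of $\M$.

\begin{proposition}\label{primary}
Let $V$ be a complete discrete valuation ring with uniformizer $x_1$. Set $R=V[x_2,\dots,x_n]$ and $\M=(x_1,\dots,x_n)$, and let $X_1$ be the blow-up of $\M$. For every $\M$-primary ideal $I$ there is a coherent ideal $\mathcal J\subseteq\OO_{X_1}$, containing a power of $\M$, such that the normalized blow-up of $I\mathcal J$ is acyclic over $R$.
\end{proposition}
\begin{proof}
Set $y_i=x_i/t$ and grade $S=R[t,\M/t]$ by $\deg y_i=1$ and $\deg t=-1$. Then
$$S=B[y_2,\dots,y_n],\qquad B=V[t,y_1]/(ty_1-x_1),$$
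and $B$ is an excellent regular domain of dimension $2$. Choose $m$ with $\M^m\subseteq I$. By Lipman's theorem and \ref{ascent}(2), there is an admissible ideal $J\subseteq S$ such that $(IS+t^mS)J\in\A(S)$.

The charts of $X_1$ are the rings $A_i=R[\M/x_i]$, and $S_{y_i}=A_i[y_i^{\pm1}]$. The degree $0$ parts of the ideals $JS_{y_i}$ define an ideal $\mathcal J$ containing a power of $\M$. Since $t^m\in IS_{y_i}$, the extension of $I\mathcal J$ to $S_{y_i}$ is $(IS+t^mS)JS_{y_i}$. Normalized blow-ups commute with the faithfully flat extension $A_i\subset A_i[y_i^{\pm1}]$. Hence the normalized blow-up of $I\mathcal J$ is acyclic over $X_1$, and $X_1$ is acyclic over $R$.
\end{proof}

To return from schemes to ideals we need a uniform version of Lipman's criterion \cite[4.1]{L3}.

\begin{lemma}\label{rees}
Let $(R,\M)$ be a normal local domain with a dualizing complex. Let $Y\to\Spec R$ be projective, birational and acyclic, with $Y$ normal and CM. Let $\LL\subseteq\OO_Y$ be an ample invertible ideal, and let $I_1,\dots,I_r$ be ideals of $R$ which become invertible on $Y$. If $k$ is large and sufficiently divisible, then $J=H^0(Y,\LL^k)$ satisfies
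$$I_1^{a_1}\cdots I_r^{a_r}J^b\in\A^*(R)\quad\text{for all }a_i\geq0,\ b\geq1.$$
\end{lemma}
\begin{proof}
Write $I^a=I_1^{a_1}\cdots I_r^{a_r}$. Generators of the ideals $I_i$ give a surjection from a polynomial algebra $\OO_Y[T]$ onto $\bigoplus_aI^a\OO_Y$. Apply Serre's vanishing theorem over $R[T]$ to this quotient, to its tensor product with the canonical sheaf $\omega_Y$, and to the kernel. For $k\gg0$, all $a$ and all $i>0$ we obtain
$$H^i(Y,I^a\LL^k)=H^i(Y,\omega_Y\otimes I^a\LL^k)=0,\qquad H^0(Y,I^a\LL^k)=I^aH^0(Y,\LL^k).$$
We may also assume that $J\OO_Y=\LL^k$ and that $J^b=H^0(Y,\LL^{kb})$ for all $b$.

Set $L=I^aJ^b$ and $\OO(1)=L\OO_Y$, which is ample. Then $R\Gamma(Y,\OO(m))=L^m$ for all $m\geq0$, the case $m=0$ being the acyclicity of $Y$. So $S=\Rees(L)$ is normal and $Y=\Proj S$. Moreover $R\Gamma_{S_+}(S)$ vanishes in degrees $m\geq0$ and equals $R\Gamma(Y,\OO(m))[-1]$ in degrees $m<0$.

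Set $d=\dim R$ and $\mathfrak M=\M+S_+$. It follows that $H^{i+1}_{\mathfrak M}(S)_m=0$ for $m\geq0$. For $m<0$ this module equals $H^i_\M(R\Gamma(Y,\OO(m)))$, which is the Matlis dual of $H^{d-i}(Y,\omega_Y(-m))$ and so vanishes for $i\neq d$. Hence $S$ is CM.
\end{proof}

Now we have all the ingredients for the main theorem.

\begin{theorem}\label{main}
Let $(R,\M)$ be a regular local ring of dimension $n\geq1$, and let $I_1,\dots,I_r$ be non-zero ideals. Assume one of the following conditions:
\begin{itemize}
\item[(1)] The ideals $I_i$ are $\M$-primary, and the completion of $R$ is a power series ring over a complete discrete valuation ring. The latter holds if $R$ contains a field or is unramified.
\item[(2)] $R$ is a local ring of a smooth scheme over a field or over an excellent Dedekind domain, or $R$ is a power series ring over a complete discrete valuation ring.
\end{itemize}
Then there is a non-zero ideal $J$, which is $\M$-primary in case (1), such that every ideal
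$$L=I_1^{a_1}\cdots I_r^{a_r}J^b,\qquad a_i\geq0,\ b\geq1,$$
is normal, and $\Rees(L)$ and $\gr_L(R)$ are Cohen-Macaulay.
\end{theorem}
\begin{proof}
Set $I=I_1\cdots I_r$.

(1) Completion gives a bijection between $\M$-primary ideals. It preserves products, integral closures and the local cohomology of Rees algebras. So we may assume that $R$ is the localization at $\M$ of the ring in \ref{primary}. That proposition gives a normal scheme $X$, projective, birational and acyclic over $R$, on which $\M$ and $I$ become invertible. It is isomorphic to $\Spec R$ outside the closed point. Apply \ref{macaulay} with $\Lambda=R$ and $\fh=\M$. We obtain a normal CM scheme $Y$ which is acyclic over $X$, hence over $R$.

A product $\LL$ of suitable positive powers of the ideals that have been blown up is invertible and ample on $Y$. It lies between a power of $\M\OO_Y$ and $\M\OO_Y$. So the ideal $J$ of \ref{rees} is $\M$-primary, and it has the required property.

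(2) By \ref{smooth} there is an ideal $J_0$ such that the normalized blow-up $X$ of $IJ_0$ is acyclic over $R$. Choose a non-zero $h\in\M IJ_0$. Then $X$ is regular outside $V(h)$. Apply \ref{macaulay} with $\fh=(h)$, and then \ref{rees} as before.
\end{proof}

As a consequence we get classes of the kind sought in \cite{CDR}.

\begin{corollary}\label{class}
Let $R$ be as in \ref{main}(1), with $n\geq2$, and let $I_1,I_2,\dots$ be $\M$-primary ideals (e.g.~all of them, if the residue field is countable). There are $\M$-primary ideals $L_1,L_2,\dots$ such that the class $\mathcal Z$ of their non-empty finite products has the following properties:
\begin{itemize}
\item[(1)] Every ideal in $\mathcal Z$ is normal and has a CM associated graded ring.
\item[(2)] Every ideal in $\mathcal Z$ is a product of the ideals $L_k$ in a unique way, up to order.
\item[(3)] $I_k$ divides $L_k$ for every $k$.
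\end{itemize}
\end{corollary}
\begin{proof}
We may assume that $R$ is complete. Suppose that $L_1,\dots,L_{k-1}$ have been chosen, and let $X$ be the normalized blow-up of their product. Let $x_1,\dots,x_n$ generate $\M$. The ideals $(x_1,\dots,x_{n-1},x_n^t)$ have pairwise distinct Rees valuations, so one of them, say $Q$, is not invertible on $X$. Let $J$ be given by \ref{main} for $L_1,\dots,L_{k-1},QI_k$, and set $L_k=QI_kJ$. Then (1) and (3) hold.

Suppose that two different products coincide. Common factors can be cancelled up to integral closure. After doing so, let $L_k$ be the factor of largest index which remains. It occurs on one side only, and the other side is invertible on $X$. Ideals with the same integral closure have the same normalized blow-up. Hence $L_k$ is invertible on $X$, and so is $Q$, a contradiction.
\end{proof}

The hypothesis on the completion of $R$ in \ref{main}(1) is used only in \ref{primary}, to obtain a tower of polynomial extensions. We do not know how to remove it.

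\begin{question}\label{que}
Does Theorem \ref{main}(1) hold for every ramified regular local ring? In Theorem \ref{main}(2), can $J$ be chosen with the same radical as $I_1\cdots I_r$?
\end{question}

\end{document}
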